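\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Triv}{Triv}
\DeclareMathOperator{\divisor}{div}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Convention}[Theorem]{Convention}
\newtheorem{Summary}[Theorem]{Summary}
\numberwithin{equation}{section}

\title{Calabi--Yau threefolds with torsion of order seventeen}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Calabi--Yau threefold; fundamental group; Brauer group; genus two fibration; torsion section}
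\subjclass[2020]{14J32; 14F35; 14F22; 14H40}

\begin{document}

\begin{abstract}
We construct smooth projective Calabi--Yau threefolds with fundamental groups of order $7$, $11$, $13$ and $17$. They arise from the Jacobians of explicit pencils of genus two curves, upon dividing by a torsion section. The threefold for the prime $17$ is rigid of Picard number two. It is derived equivalent to a simply connected Calabi--Yau threefold whose Brauer group contains an element of order $17$. We also prove that semistable genus two fibrations on rational surfaces cannot supply a larger prime.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

The torsion in the integral cohomology of a Calabi--Yau threefold $Y$ is encoded in two finite groups: the abelianization of $\pi_1(Y)$, and the Brauer group $\Br(Y)=H^3(Y,\Z)_{\rm tors}$. It is an open problem which groups occur, and even which primes can divide their orders. The problem has received much attention, since non-simply connected threefolds are needed in heterotic string theory, and since mirror symmetry and derived equivalences tend to interchange the two groups.

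There have been several systematic searches. Batyrev and Kreuzer computed both groups for all toric hypersurfaces \cite{BK}, Bouchard and Donagi classified free quotients of fiber products of rational elliptic surfaces \cite{BD}, and Braun treated the complete intersections in products of projective spaces \cite{Braun}. Groups of order $64$ come from a pencil of $(1,8)$-polarized abelian surfaces \cite{GPo,GPa,BH}. Throughout these examples, the only primes which appear are $2$, $3$ and $5$. Our first main result shows that every prime up to $17$ occurs.

\begin{Theorem}
\label{thm1}
For each $p\in\{7,11,13,17\}$ there is a Calabi--Yau threefold $Y_p$ with
\[
\pi_1(Y_p)\cong\Z/p\Z .
\]
More precisely:
\begin{enumerate}
\item[(i)] the universal cover of $Y_p$ compactifies the Jacobian fibration of the pencil of genus two curves given by \eqref{eq:F} and Table \ref{T1};
\item[(ii)] the deck transformations are translations by torsion sections;
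\item[(iii)] for $p=13,17$ one has $h^{1,1}(Y_p)=2$ and $h^{2,1}(Y_p)=0$.
\end{enumerate}
\end{Theorem}

Passing to the dual fibration moves the torsion into the Brauer group.

\begin{Theorem}
\label{thm2}
For $p=13,17$ there is a simply connected Calabi--Yau threefold $\hat Y_p$ such that $\Br(\hat Y_p)$ contains an element of order $p$. It has $h^{1,1}=2$ and $h^{2,1}=0$, and it is derived equivalent to $Y_p$.
\end{Theorem}

We do not know whether $17$ is the largest prime possible for Calabi--Yau threefolds. It is the limit of the semistable form of our construction:

\begin{Proposition}
\label{prop:max}
Let $S\to\PP^1$ be a relatively minimal semistable genus two fibration with a section on a smooth projective rational surface. If its Jacobian has a section of prime order $p$, then $p\leq 17$.
\end{Proposition}

\begin{Remark}
The proofs combine several known techniques. Jacobians of genus two pencils were used to build Calabi--Yau threefolds by Saito \cite{Saito} and by Donagi--Gao--Schulz \cite{DGS}; free quotients by translations appear in \cite{DGS,GPo,BD}. Our local models are instances of Mumford's toroidal construction \cite{Mumford,Nakamura}. We force torsion by writing a sextic in two ways as a square plus a polynomial with few roots. This method is due to Flynn \cite{Flynn} and Lepr\'evost \cite{Lep1,Lep2}, who found families with torsion of order $11$, resp.\ $13,15,17,19,21$; our pencil for $p=11$ is Flynn's. What has to be arranged here is that the canonical bundle is trivial and that the translation stays free on \emph{every} degenerate fiber. The passage from Theorem \ref{thm1} to Theorem \ref{thm2} follows Schnell \cite{Schnell} and Addington \cite{Add}.
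\end{Remark}

The paper is organized as follows. Sections \ref{s:deg} and \ref{s:toric} are local: they provide smooth models for degenerating Jacobians and a criterion for a translation to be free. In Sections \ref{s:pencils} and \ref{s:fibers} we write down the four pencils and determine their singular fibers, with $p=17$ as running example. Theorem \ref{thm1} is proved in Section \ref{s:proof}, Theorem \ref{thm2} in Section \ref{s:dual}, and Proposition \ref{prop:max} in Section \ref{s:max}.

\begin{Convention}
We work over $\C$. A Calabi--Yau threefold is a smooth projective threefold with trivial canonical bundle and finite fundamental group. We put $\ee(w)=\exp(2\pi i w)$, componentwise for vectors, and $\omega=\ee(1/3)$.
\end{Convention}

\section{Degenerations of genus two curves}
\label{s:deg}

Let $\Delta$ be a small disc with coordinate $t$, and $\Delta^*=\Delta\setminus\{0\}$. Consider a family
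\[
C_t:\quad y^2=F(x,t),
\]
where $F$ is a binary sextic, written in the affine coordinate $x$, which is holomorphic in $t$ and has distinct roots for $t\ne0$. Two kinds of central fibers will concern us.
\begin{itemize}
\item \emph{Type $N$.} The sextic $F(x,0)$ has one double root and four simple roots, and the total space is smooth.
\item \emph{Type $\Theta(a,b,c)$.} The sextic $F(x,0)$ is the square of a cubic form with distinct roots. Thus $C_0$ consists of two rational curves meeting in three nodes. At these the total space has local equations $uv=t^a$, $uv=t^b$, $uv=t^c$.
\end{itemize}
We call $a,b,c$ the \emph{thicknesses} of the nodes. Let $S\to\Delta$ be the minimal resolution of the total space. In type $\Theta(a,b,c)$, the dual graph of $S_0$ consists of two vertices joined by three paths of lengths $a,b,c$. In both types $C_0$ is stable, and $dx/y$, $x\,dx/y$ form a basis of the Hodge bundle over $\Delta$.

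Choose a symplectic basis of $H_1(C_t,\Z)$ with $A$-cycles $e_1,e_2$ such that the vanishing cycles are $e_1$ in type $N$, and $e_1,e_2,e_1-e_2$ in type $\Theta$. Let $V\subset\Z e_1+\Z e_2=\Z^2$ be their span. By the classical theory of degenerating periods \cite[Ch.~III]{Fay}, \cite{Namikawa}, the normalized differentials form another basis of the Hodge bundle over $\Delta$, and the period matrix is
\[
\tau(t)=\frac{\log t}{2\pi i}\,G+\tau_0(t),\qquad
G=\begin{pmatrix}1&0\\0&0\end{pmatrix}\quad\text{resp.}\quad
G=\begin{pmatrix}a+c&-c\\-c&b+c\end{pmatrix},
\]
with $\tau_0$ holomorphic on $\Delta$. In type $N$, the entry $\tau_{22}(0)$ is the period of the normalization of $C_0$. We put
\[
d=1\quad\text{resp.}\quad d=\det G=ab+bc+ca .
\]

A torsion section of the Jacobians $J_t=\C^2/(\Z^2+\tau\Z^2)$ over $\Delta^*$ has the form
\[
T=\alpha+\tau\beta,\qquad \alpha,\beta\in\Q^2,\quad G\beta\in\Z^2 .
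\]
We call $T$ \emph{toric} if it lies in the subgroup $V\otimes\Q/\Z$ of $H_1(C_t,\Q/\Z)$. This can be tested on divisors.

\begin{Lemma}
\label{lem:toric}
Let the torsion section $T$ be represented by an integral combination $D$ of sections of the family of curves, none of which passes through a node of $C_0$. Assume that $T$ is toric.
\begin{enumerate}
\item In type $N$, the pull-back of $D$ to the normalization of $C_0$ is principal.
\item In type $\Theta(a,b,c)$, let $\pm k$ be the degrees of $D$ on the two components of $C_0$. Then $k\cdot abc/d$ is an integer.
\end{enumerate}
\end{Lemma}

\begin{proof}
Up to sign, $T$ is the flat line bundle on $C_t$ whose holonomy is given by intersection with $T\in H_1(C_t,\Q/\Z)$. As $T$ is toric, this character factors through the first homology of the dual graph of $S_0$. Hence the flat bundle extends to a line bundle $\mathcal N$ on $S$ which is trivial on the normalization of every component of $S_0$. Since $\mathcal N(-D)$ is trivial on the smooth fibers, its direct image is invertible. Therefore $\mathcal N\cong\mathcal O_S(D+Z)$ for a divisor $Z$ supported on $S_0$. This proves (1).

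In case (2), $D+Z$ has degree zero on every component of $S_0$. So the multiplicities of $Z$ vary linearly along each of the three paths. Let $h\in\Z$ be the difference of the multiplicities at the two ends. The condition at either end reads $h(1/a+1/b+1/c)=\pm k$, so $h=\pm k\cdot abc/d$.
\end{proof}

\section{Toroidal models}
\label{s:toric}

Let $J\to\Delta^*$ be the Jacobian fibration. Denote by $\mathcal L$ the line bundle of twice a symmetric theta divisor, normalized to be trivial along the zero section. Regarding $dx/y$ and $x\,dx/y$ as invariant forms on $J_t$, we obtain a $3$-form
\begin{equation}
\label{eq:Omega}
\Omega=dt\wedge\Big(\frac{dx}{y}\wedge\frac{x\,dx}{y}\Big)
\end{equation}
on $J$. It is invariant under translation by sections.

\begin{Proposition}
\label{prop:model}
In types $N$ and $\Theta(a,b,c)$, the fibration $J$ extends to a proper map $M\to\Delta$ from a complex manifold, with the following properties.
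\begin{enumerate}
\item $\Omega$ extends to a nowhere vanishing holomorphic form on $M$.
\item $\mathcal L^{d}$ extends to a line bundle which is ample on the central fiber $M_0$.
\item $M_0$ is reduced and has $d$ components. Its Euler number is $0$ in type $N$ and $2d$ in type $\Theta$.
\item Translation by a torsion section $T$ extends to $M$. If $T$ is not toric, then it has no fixed point, and in type $\Theta$ it preserves no component of $M_0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The exponential map presents $J$ as the quotient of $\Delta^*\times(\C^*)^2$ by the maps
\[
\gamma_m(t,z)=\big(t,\;t^{Gm}\,\ee(\tau_0(t)m)\,z\big),\qquad m\in\Z^2 .
\]
We decompose $V\otimes\R$ into simplices with vertex set $V$. In type $N$ we use the unit intervals. In type $\Theta$ we use the triangles cut out by the lines $u_1\in\Z$, $u_2\in\Z$, $u_1+u_2\in\Z$. Place the decomposition at height one in $\R^2\times\R$ and take the cones over its cells. This fan defines a smooth toric threefold, locally of finite type. The function $t$ vanishes simply along each boundary divisor $D_u$ $(u\in V)$. Let $X$ be the preimage of $\Delta$ under $t$.

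The decomposition is invariant under translation by $V$. Hence $\gamma_m$ extends to $X$, mapping $D_u$ to $D_{u+Gm}$. For small $\Delta$, this action of $\Z^2$ is free and properly discontinuous, and $M=X/\Z^2$ is proper over $\Delta$. This is Mumford's construction in its analytic form, see \cite{Mumford,Nakamura} and \cite[Part~II]{HKW}.

(1) Up to a unit on $\Delta$, the form $\Omega$ equals $dt\wedge dz_1/z_1\wedge dz_2/z_2$. This is $t$ times the invariant volume form of the torus, which has a simple pole along each $D_u$.

(2) The bundle $\mathcal L$ has factor of automorphy $\ee(-\langle\tau m,m\rangle)z^{-2m}$. This is a unit on $\Delta$ times the monomial $t^{-\langle Gm,m\rangle}z^{-2m}$. Define a quadratic form on $V$ by
\[
Q(u)=u_1^2\qquad\text{resp.}\qquad Q(u)=d\,\langle G^{-1}u,u\rangle=bu_1^2+au_2^2+c(u_1+u_2)^2 .
\]
It satisfies $Q(u+Gm)=Q(u)+2d\langle u,m\rangle+d\langle Gm,m\rangle$. This identity says that the factor of automorphy of $\mathcal L^d$ defines an action of $\Z^2$ on $\mathcal O_X(\sum Q(u)D_u)$. The quotient is the required extension. It suffices to check ampleness on the normalized components of $M_0$.

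In type $\Theta$ these are the compact toric surfaces $D_u$. A toric curve corresponds to an edge $ww'$ shared by two triangles $uww'$ and $u'ww'$, where $u+u'=w+w'$. The degree on this curve is
\begin{equation}
\label{eq:convex}
Q(u)+Q(u')-Q(w)-Q(w')\in\{2a,2b,2c\},
\end{equation}
so it is positive. In type $N$, the normalization is $D_0/\langle\gamma_{e_2}\rangle$ with $D_0=\PP^1\times\C^*$. This is an elliptic ruled surface with two disjoint sections of self-intersection zero, so its cone of curves is spanned by such a section and a ruling. Our bundle has degree $2$ on both.

(3) The components of $M_0$ are indexed by $V/G\Z^2$. The Euler number counts the zero-dimensional strata, that is, the triangles modulo $G\Z^2$.

(4) Translation by $T=\alpha+\tau\beta$ lifts to multiplication by $t^{G\beta}\ee(\alpha+\tau_0\beta)$. Since $G\beta\in V$, this extends to an automorphism $\tilde T$ of $X$ commuting with all $\gamma_m$. It permutes the torus orbits in the central fiber by translating the cells by $G\beta$.

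Suppose in type $\Theta$ that $T$ preserves a point or a component of $M_0$. Then some cell is invariant under translation by $G\beta-Gm$ for some $m\in\Z^2$. Hence $\beta=m$, and $T$ is toric because $V=\Z^2$.

In type $N$ we have $\beta_1\in\Z$, so we may assume $\beta_1=0$. Suppose that $\tilde T$ and $\gamma_m$ agree at a point with $t=0$. Comparing cells gives $m_1=0$. Comparing the invertible coordinate $z_2$ gives $\alpha_2+\tau_{22}(0)(\beta_2-m_2)\in\Z$. As $\tau_{22}(0)$ is not real, $\alpha_2$ and $\beta_2$ are integers, and again $T$ is toric.

Finally, a non-zero torsion section acts without fixed points on the smooth fibers.
\end{proof}

\begin{Remark}
\label{rem:inv}
In type $\Theta$, let $\iota$ be an automorphism of $J$ which covers $t\mapsto -t$ and preserves the zero section and the polarization. Then $\iota$ extends to $M$. Indeed, it commutes with the monodromy, so it preserves $V$ and $G$. It therefore lifts to $(t,z)\mapsto(-t,g(z))$, where $g\in\mathrm{GL}(V)$ preserves $Q$. The positivity of \eqref{eq:convex} means that our triangulation is the Delaunay decomposition of $Q$. Hence $g$ preserves the fan.
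\end{Remark}

\section{Four pencils with a torsion section}
\label{s:pencils}

Table \ref{T1} lists polynomials $W,R,A_0,A_\infty\in\C[x]$ and an integer $m$ for each of our primes. For $p=7$, the parameter $\lambda\neq0$ is taken sufficiently small.

\begin{table}[ht]
\[
\begin{array}{|c||c|c|c|c|c|}
\hline
p & W & R & m & A_0 & A_\infty\\
\hline\hline
7 & x & x^2+\lambda x+1 & 2 & x(x^2+\lambda x+1) & x(x+\lambda)\\
11 & 1 & x & 4 & x(x^2+x+1) & x-1\\
13 & 1 & x & 5 & x(x^2+1) & x^2-1\\
17 & x-1 & x & 4 & x(x-1)(x-\omega) & (x-1)(x-\omega^2)\\
\hline
\end{array}
\]
\caption{Data for the four pencils}
\label{T1}
\end{table}

Put $H_+=WR^m$, $H_-=WR$ and $A_\pm=A_0\pm tA_\infty$. In every row we have $H_+-H_-=A_0A_\infty$. Hence the following three expressions agree:
\begin{equation}
\label{eq:F}
F(x,t)=A_+^2-4tH_+=A_-^2-4tH_-=A_\infty^2t^2-2(H_++H_-)t+A_0^2 .
\end{equation}
This is a monic sextic in $x$, and we shall see in Section \ref{s:fibers} that its roots are distinct for general $t$. So $y^2=F$ is a curve of genus two over $K=\C(t)$, with two rational points $\infty_\pm$ at which $y\sim\pm x^3$. From now on $J$ denotes its Jacobian, and
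\[
E=\infty_+-\infty_-,\qquad T=[E]\in J(K).
\]
At a root $\xi$ of $R$ we have $A_0(\xi)=0\neq A_\infty(\xi)$. This gives a point $P_\xi=(\xi,tA_\infty(\xi))$, distinct from its hyperelliptic conjugate $\bar P_\xi$. Let $D=\sum_\xi(P_\xi-\bar P_\xi)$.

\begin{Lemma}
\label{lem:order}
The surface $y^2=F(x,t)$ is rational. The section $T$ has order $p$, and $[D]$ is a multiple of $T$.
\end{Lemma}

\begin{proof}
Over $\C(x)$ the equation defines a smooth conic with the rational point $(t,y)=(0,A_0)$. This proves the first claim. Next consider
\[
g_\pm=\frac{y-A_\pm}{y+A_\pm}=\frac{-4tH_\pm}{(y+A_\pm)^2}.
\]
Their zeros and poles lie over $x=\infty$ and over the roots of $WR$. A root of $W$ gives a Weierstrass point, where $y$ vanishes simply and $A_\pm$ at least doubly, so $g_\pm$ is a unit there. With $n_\pm=6-\deg H_\pm$ we obtain
\[
\divisor g_+=mD+n_+E,\qquad \divisor g_-=-D+n_-E .
\]
Thus $[D]=n_-T$, and $g_+g_-^m$ has divisor $(n_++mn_-)E$. The coefficient equals $7,22,26,17$ in the four cases.

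For $p=11,13$, the function $h=(y-A_+)(y-A_-)^m/x^m$ has no zeros or poles away from $\infty_\pm$. Its quotient by its hyperelliptic conjugate is $\pm g_+g_-^m$, so $\divisor h=pE$. Hence $pT=0$ in all cases. Since $\infty_+\ne\infty_-$, we have $T\neq0$.
\end{proof}

\begin{Example}[$p=17$]
The pencil reads
\[
y^2=(x-1)\Big((x-1)\big(x(x-\omega)+t(x-\omega^2)\big)^2-4tx^4\Big),
\]
and the two relations are $4[D]+T=0$ and $[D]=4T$.
\end{Example}

\section{Singular fibers}
\label{s:fibers}

\subsection{The fibers at $0$ and $\infty$}

We have $F(x,0)=A_0^2$, and $A_0$ has distinct roots. So the fiber at $t=0$ is of type $\Theta$. By the Morse lemma, the thickness at a root $\xi$ of $A_0$ is the order in $t$ of the critical value of $F(\cdot,t)$ near $\xi$. Three cases occur.
\begin{itemize}
\item If $H_+(\xi)\ne0$, the thickness is $1$.
\item If $W(\xi)=0$, then $F=(x-\xi)(c_1(x-\xi)+c_2t+\cdots)$ with $c_1c_2\neq0$. The thickness is $2$.
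\item If $A_\infty(\xi)\ne0$ and one of $H_\pm$ vanishes to order $\mu\geq2$ at $\xi$, the thickness is $\mu+1$. To see this, use $w=A_\pm$ and $t$ as local coordinates. Then $F=w^2-4tH_\pm$, where $H_\pm\in(w,t)^\mu$ has order exactly $\mu$ along $w=0$. The critical point has $w=O(t^\mu)$, and $2\mu>\mu+1$.
\end{itemize}
The substitution $(t,y)\mapsto(1/t,y/t)$ interchanges $A_0$ and $A_\infty$ in \eqref{eq:F}, and it preserves the form \eqref{eq:Omega} up to sign. For $p\neq11$, the binary cubic $A_\infty$ has three distinct roots. One of them is $x=\infty$, where the binary sextic $H_-$ vanishes to order $n_-$. So the same rules determine the fiber at $t=\infty$.

For $p=11$ the fiber at $t=\infty$ needs a quadratic base change. Substituting
\begin{equation}
\label{eq:bc}
t=r^{-2},\qquad x=(rw)^{-1},\qquad y=(rw)^{-3}\eta
\end{equation}
into $y^2=A_-^2-4tH_-$ and into \eqref{eq:Omega} gives
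\begin{equation}
\label{eq:11}
\eta^2=\big(1+rw+(r^2-1)w^2+rw^3\big)^2-4r^3w^5,\qquad
\Omega=2\,dr\wedge\Big(\frac{dw}{\eta}\wedge\frac{w\,dw}{\eta}\Big).
\end{equation}
At $r=0$ this family has type $\Theta$, with nodes at $w=1,-1,\infty$ of thicknesses $3,3,4$.

\subsection{The other fibers}

An irreducible fiber with two nodes would force the translation by $T$ to have fixed points. We therefore have to make sure that the remaining nodes lie in different fibers.

\begin{Lemma}
\label{lem:N}
Every singular fiber with $t\neq0,\infty$ is of type $N$. There are $5,3,4,4$ of them for $p=7,11,13,17$, respectively.
\end{Lemma}

\begin{proof}
Let $t\neq0,\infty$. Then $F(\cdot,t)$ vanishes neither at $x=\infty$ nor at a root of $R$, and it vanishes simply at a root of $W$. At any other root we have $\partial F/\partial t\neq0$, because the discriminant of $F$ with respect to $t$ is $16H_+H_-$. Hence the surface is smooth there, and the curve $F=0$ is locally the graph of a branch of
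\begin{equation}
\label{eq:branch}
t=\big(\sqrt{H_+}+\sqrt{H_-}\big)^2/A_\infty^2 .
\end{equation}
The multiple roots of $F(\cdot,t)$ are the critical points of these branches. We have to show that the critical points with value in $\C^*$ are simple and have pairwise distinct values, and we have to count them.

For $p=13$ the branches are $t=x$ and $t=x(x^2+1)^2/(x^2-1)^2$. The critical points in question are the roots of $x^4-8x^2-1$. Two are real and two are purely imaginary. Since the second branch is an odd real function, we get two opposite real and two opposite imaginary values, all non-zero.

For $p=11$ put $x=s^2$. Then \eqref{eq:branch} becomes $t=\rho^2$ with $\rho=s(s^2-s+1)/(s-1)$. The finite critical values of $\rho$ are the roots of the discriminant
\[
4\rho^3-20\rho^2-4\rho-3 .
\]
This cubic is irreducible over $\Q$, as $2\rho$ satisfies an Eisenstein equation at $2$. So its roots are distinct and non-zero, and no two of them are opposite.

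For $p=7$ put $x=s(2-\lambda s)/(s^2-1)$. Then $\sqrt R=(s^2-\lambda s+1)/(s^2-1)$, and \eqref{eq:branch} becomes
\[
t=\frac{s(s^2-\lambda s+1)^2}{(s^2-1)(2-\lambda s)} .
\]
This map has degree five for all small $\lambda$. For $\lambda\ne0$ it has two critical points over $0$ and one over $\infty$, hence five more. For $\lambda=0$ it has a triple pole, and the critical points with value in $\C^*$ are the roots of $3s^4-6s^2-1$. Their values are distinct by the argument used for $p=13$. So for small $\lambda\neq0$, four of the five critical values are close to these, and the fifth is close to $\infty$.

The case $p=17$ is worked out in Example \ref{ex:17}.
\end{proof}

\begin{Example}[$p=17$ cont'd]
\label{ex:17}
With $x=s^2$, equation \eqref{eq:branch} becomes $t=\omega\,\theta(s)$, where
\[
\theta(s)=\omega^2\,\frac{s^2(s+1)(s+\omega^2)^2}{(s-1)(s-\omega)^2},\qquad \theta(-1/s)=-1/\theta(s).
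\]
Put $v=s-1/s$ and $\delta=\omega-\omega^2=\sqrt{-3}$. Then
\begin{align*}
\frac{\theta'}{\theta}&=\frac 2s\cdot\frac{v^2-\delta v+\delta}{v(v-\delta)},\\
\theta-\frac1\theta&=\frac{\omega^2v^5+(\delta-3)v^4+(\delta-1)v^3+4(\delta-1)v^2+4(\delta+1)v+4}{v(v-\delta)^2}.
\end{align*}
The discriminant $-3-4\delta$ of $v^2-\delta v+\delta$ has norm $57$. So neither it nor its negative is a square in $\Q(\omega)$, and the two roots $v_1,v_2$ lie outside $\Q(\omega,i)$. In particular $v_j\neq\pm2i$, so each $v_j$ gives two simple critical points $s,-1/s$. Reducing the second formula modulo $v^2-\delta v+\delta$, we find at these points
\[
\theta-\frac1\theta=\frac{(16-4\delta)v_j-33-\delta}{6}.
\]
These two numbers are different, and neither equals $\pm2i$. Hence the four critical values are distinct.
\end{Example}

\begin{Summary}
\label{sum}
The singular fibers are as follows. For $p=11$, the entries for $t=\infty$ refer to the base change \eqref{eq:bc}.
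\[
\begin{array}{c||c|c||c|c||c}
p & t=0 & abc/d & t=\infty & abc/d & \text{fibers of type }N\\
\hline
7 & \Theta(2,3,3) & 18/21 & \Theta(1,2,4) & 8/14 & 5\\
11 & \Theta(1,1,5) & 5/11 & \Theta(3,3,4) & 36/33 & 3\\
13 & \Theta(1,1,6) & 6/13 & \Theta(1,1,6) & 6/13 & 4\\
17 & \Theta(1,2,5) & 10/17 & \Theta(1,2,5) & 10/17 & 4
\end{array}
\]
\end{Summary}

\begin{Lemma}
\label{lem:free}
No non-zero multiple of $T$ is toric at any of the fibers in Summary \ref{sum}.
\end{Lemma}

\begin{proof}
The toric sections form a group and $T$ has prime order. So it suffices to find one non-toric multiple at each fiber. We apply Lemma \ref{lem:toric}.

At a fiber of type $N$, the points $\infty_\pm$ are distinct smooth points. Their difference is not principal on the normalization, which has genus one.

At $t=0$, the points $\infty_\pm$ lie on different components and avoid the nodes. The same holds at $r=0$ in \eqref{eq:11}, where they become $(w,\eta)=(0,\pm1)$. So $k=1$ for the divisor $E$, while $abc/d\notin\Z$.

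At $t=\infty$ for $p\ne11$ we use $D$, which represents a multiple of $T$. The points $P_\xi$ specialize to smooth points on the component $y/t=A_\infty$. So $k=2$ for $p=7$, and $k=1$ for $p=13,17$. Again $k\cdot abc/d\notin\Z$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}
\label{s:proof}

Let $U\subset\PP^1$ be the set of smooth fibers and $J_U\to U$ the relative Jacobian. The form $\Omega$ has no zeros on $J_U$. We complete $J_U$ to a compact complex manifold $M_p\to\PP^1$ by gluing in the models from Proposition \ref{prop:model}. One fiber needs an extra step.

\subsection{The fiber at $\infty$ for $p=11$}

Let $M'$ be the model of the family \eqref{eq:11} over the $r$-disc. By Remark \ref{rem:inv}, the deck transformation of the base change extends to an involution $\iota$ of $M'$. It preserves the pull-back of $\Omega$, which vanishes nowhere on $M'$ by \eqref{eq:11}. So at each fixed point $\iota$ has eigenvalues $1,-1,-1$. Consequently $M'/\iota$ has transversal $A_1$-singularities along disjoint smooth curves in the central fiber. Blowing them up gives a crepant resolution, and this is the model which we glue in.

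The form $\Omega$ extends to it without zeros. Take the norm under $\iota$ of the bundle from Proposition \ref{prop:model}(2), raise it to a high power and subtract the exceptional divisor. This extends a power of $\mathcal L$ to a bundle which is ample on the central fiber. Translation by $T$ commutes with $\iota$, so it acts on $M'/\iota$ and on the blow-up. It has no fixed points there: an equality $T(x)=\iota(x)$ on $M'$ would make $x$ a fixed point of the translation by $2T$, contradicting Lemma \ref{lem:free} and Proposition \ref{prop:model}(4).

\subsection{The fundamental group}

In all four cases, $\Omega$ trivializes the canonical bundle of $M_p$. Some power of $\mathcal L$ extends to a line bundle which is ample on every fiber of $M_p\to\PP^1$, so $M_p$ is projective. Its restriction to $U$ is algebraically isomorphic to $J_U$, since an abelian scheme is determined by its variation of Hodge structure \cite[4.4.3]{Deligne}.

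\begin{Lemma}
\label{lem:sc}
The threefold $M_p$ is simply connected.
\end{Lemma}

\begin{proof}
The group $\pi_1(J_U)=\pi_1(J_t)\rtimes\pi_1(U)$ surjects onto $\pi_1(M_p)$. The second factor maps trivially, because the zero section extends to $\PP^1$. The first factor is generated by loops on the curve $C_t$, embedded in $J_t$ by the Abel--Jacobi map with base point $\infty_-$. These embeddings form a rational map from the surface $y^2=F(x,t)$ to $M_p$. It becomes a morphism on some smooth projective model of that surface, which is rational by Lemma \ref{lem:order} and hence simply connected. So the loops are contractible in $M_p$.
\end{proof}

By Lemma \ref{lem:free} and Proposition \ref{prop:model}(4), the group $\langle T\rangle\cong\Z/p\Z$ acts freely on $M_p$. It preserves $\Omega$. Hence
\[
Y_p=M_p/\langle T\rangle
\]
is a Calabi--Yau threefold with fundamental group $\Z/p\Z$, and (i) and (ii) hold.

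\subsection{Hodge numbers}
\label{ss:hodge}

We recall Shioda's description of the Mordell--Weil group \cite{Shioda}. Let $S\to\PP^1$ be a fibration with a section on a smooth projective rational surface, with Jacobian $J$. Let $\Triv\subset\NS(S)$ be spanned by the section and all fiber components. Then
\begin{equation}
\label{eq:ST}
J(K)\cong\NS(S)/\Triv .
\end{equation}
The lattice $\Triv$ is the orthogonal sum of a unimodular lattice of rank two and one lattice $L_v$ for each reducible fiber, of rank one less than the number of components. For a semistable fiber, $L_v^\vee/L_v$ is the critical group of the dual graph. In type $\Theta(a,b,c)$, the lattice $L_v$ has rank $a+b+c-2$ and $|L_v^\vee/L_v|=d$.

\begin{Lemma}
\label{lem:MW}
Let $p=13$ or $17$. Then $J(K)=\langle T\rangle$, and the N\'eron--Severi group of $J$ over $K$ has rank one.
\end{Lemma}

\begin{proof}
Let $S$ be the relatively minimal smooth model of the pencil. By Summary \ref{sum}, its fibers have $8+8+4=20$ nodes. So $e(S)=-4+20=16$, and $\NS(S)$ is unimodular of rank $14$. The lattice $\Triv$ has rank $2+6+6$ and determinant $\pm p^2$. By \eqref{eq:ST}, the group $J(K)$ has order $p$.

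If the N\'eron--Severi rank were larger than one, $J$ would have a non-scalar endomorphism over $K$. It commutes with the Picard--Lefschetz transvection at a fiber of type $N$, so the vanishing cycle is an eigenvector with rational eigenvalue. Hence $J$ contains an elliptic curve $J'$ over $K$. Either $J'$ or $J/J'$ has a $K$-point of order $p$. That curve is constant, since $X_1(p)$ has positive genus. But $J$ has totally degenerate reduction at $t=0$, a contradiction.
\end{proof}

Let $p=13$ or $17$. By Proposition \ref{prop:model}(3), we have $e(M_p)=2p+2p$, so $e(Y_p)=4$. The two reducible fibers of $M_p$ have $p$ components each, and $\langle T\rangle$ permutes them transitively. Thus \emph{all fibers of $Y_p\to\PP^1$ are integral}. The generic fiber $A=J/\langle T\rangle$ is isogenous to $J$, so $\Pic(A)$ has rank one by Lemma \ref{lem:MW}. Adding the class of a fiber gives $h^{1,1}(Y_p)=\rho(Y_p)=2$. Then $e=2(h^{1,1}-h^{2,1})$ gives $h^{2,1}(Y_p)=0$. This proves (iii) and completes the proof of Theorem \ref{thm1}. \qed

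\section{The dual fibration}
\label{s:dual}

In this section $p=13$ or $17$. We use the following two results.
\begin{itemize}
\item (Bridgeland--Maciocia \cite[Thm.~1.2]{BM}) Let $Y\to\PP^1$ be an abelian surface fibration on a Calabi--Yau threefold. Let $\hat Y$ be a three-dimensional irreducible component of the relative moduli space of semistable sheaves on the fibers, dominating $\PP^1$. Assume that it consists of stable sheaves and carries a universal sheaf. Then $\hat Y$ is smooth and projective, and $D^b(\hat Y)\cong D^b(Y)$.
\item (Addington \cite{Add}) Derived equivalent Calabi--Yau threefolds have the same value of $|H_1(Y,\Z)|\cdot|\Br(Y)|$. This number is the order of the torsion subgroup of the topological $K$-group $K^1(Y)$.
\end{itemize}

Let $\hat Y_p$ be the component of the relative moduli space for $Y_p\to\PP^1$ which contains $\Pic^0$ of the smooth fibers. All fibers are integral by \S\ref{ss:hodge}. So the sheaves in question are torsion-free of rank one on their fiber, and in particular stable. They have Euler pairing $\pm1$ with the structure sheaf of the zero section, so a universal sheaf exists \cite[Thm.~4.6.5]{HL}. Hence $\hat Y_p$ is smooth, projective and derived equivalent to $Y_p$. In particular, its canonical bundle is trivial.

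\begin{Lemma}
The threefold $\hat Y_p$ is simply connected.
\end{Lemma}

\begin{proof}
Over $U$, the fibration $\hat Y_p\to\PP^1$ is the abelian scheme dual to $J_U/\langle T\rangle$. As in the proof of Lemma \ref{lem:sc}, the zero section shows that $\pi_1(\hat Y_p)$ is a quotient of the monodromy coinvariants of $H_1(\hat A_t,\Z)$. The character group of these coinvariants is the torsion subgroup of $A(K)$. We show that it vanishes.

A torsion point of $A(K)$ lifts to a torsion point $x\in J_t$ with $\gamma x-x\in\langle T\rangle$ for all $\gamma\in\pi_1(U)$. Let $\gamma$ be a loop around one singular fiber, and $V$ the span of its vanishing cycles. The Picard--Lefschetz formula gives $\gamma x-x\in V\otimes\Q/\Z$. By Lemma \ref{lem:free} this group meets $\langle T\rangle$ trivially, so $\gamma x=x$. Such loops generate $\pi_1(U)$. Hence $x\in J(K)=\langle T\rangle$ by Lemma \ref{lem:MW}, and the image of $x$ in $A$ is zero.
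\end{proof}

\subsection*{Proof of Theorem \ref{thm2}}
We have shown that $\hat Y_p$ is a simply connected Calabi--Yau threefold, derived equivalent to $Y_p$. The Hochschild homology groups of a Calabi--Yau threefold in degrees $0$ and $1$ have dimensions $2+2h^{1,1}$ and $h^{2,1}$. So $\hat Y_p$ has the same Hodge numbers as $Y_p$. Finally, Addington's result gives
\[
|\Br(\hat Y_p)|=p\cdot|\Br(Y_p)| .
\]
Hence $\Br(\hat Y_p)$ contains an element of order $p$. \qed

\section{Non-existence of larger primes for semistable pencils}
\label{s:max}

We conclude with the proof of Proposition \ref{prop:max}. The Hodge bundle of $S\to\PP^1$ has degree $\chi(\mathcal O_S)+1=2$. The slope inequality \cite{Xiao} gives $K_{S/\PP^1}^2\geq4$, so $K_S^2\geq-4$ and $\rho(S)=10-K_S^2\leq14$. In the notation of \S\ref{ss:hodge}, it follows that
\begin{equation}
\label{eq:rank}
\sum_v\operatorname{rank}L_v\leq12 .
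\end{equation}
Suppose that there is a section of prime order $p\geq19$. By \eqref{eq:ST}, it defines an integral overlattice of $\Triv$ of index $p$. Hence $\bigoplus_vL_v^\vee/L_v$ contains an element of order $p$ which is isotropic for the $\Q/\Z$-valued discriminant pairing.

The dual graph of a fiber has first Betti number at most two. Unless it is a graph $\Theta(a,b,c)$, its critical group is a product of cyclic groups whose orders are the lengths of its cycles. These lengths are at most $13$ by \eqref{eq:rank}. So only fibers of type $\Theta$ contribute to the $p$-part. For those we have $a+b+c\leq14$, and therefore
\[
d\leq(a+b+c)^2/3<p^2 .
\]
Thus a single fiber contributes at most a group $\Z/p\Z$ with a non-degenerate pairing, which has no non-zero isotropic element. So at least two fibers have $p\mid d$.

Now $d\geq19$ requires $a+b+c\geq8$, that is, $\operatorname{rank}L_v\geq6$. By \eqref{eq:rank} there are exactly two such fibers, both with $a+b+c=8$. The five partitions of $8$ into three parts give $d=13,17,19,20,21$. Hence $p=19$, and both fibers have type $\Theta(1,3,4)$. The $p$-part of the discriminant group is then the orthogonal sum of two isometric copies of $\Z/19\Z$. It has no non-zero isotropic element, because $-1$ is not a square modulo $19$. This contradiction proves Proposition \ref{prop:max}. \qed

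\end{document}
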